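\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\ve}{\varepsilon}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bo}{\overline{\omega}}
\newcommand{\bP}{\overline{\Psi}}
\newcommand{\brak}[1]{\langle #1\rangle}
\newcommand{\lk}{\lesssim_K}
\newcommand{\head}[1]{\vspace{2mm}\noindent\underline{\textsc{#1}}}
\newcommand{\topic}[1]{\vspace{2mm}\noindent\textbf{#1}}
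\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Nonlinear Inviscid Damping and Asymptotic Stability\\ for the 2D Euler equation in Domains without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the 2D Euler equations in an arbitrary smooth bounded domain, near a steady flow of constant vorticity. The vorticity perturbation $\omega$ is initially of size $\epsilon\ll1$ in a Gevrey class, and is supported in a ring of closed streamlines across which the period has nonzero derivative. We show that there are a nearby steady flow $U_\infty=\nabla^\perp\Psi_\infty$, with angle and frequency variables $(\theta_\infty,v_\infty)$, and a profile $f_\infty$ such that, for all $t\ge1$,
\begin{align*}
&t\|U(t)-U_\infty\|_{L^\infty}+t^2\|U(t)\cdot\nabla\Psi_\infty\|_{L^\infty}\lesssim\epsilon, &&\text{(Inviscid Damping)}\\
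&\|\omega(t)-f_\infty(\theta_\infty-tv_\infty,v_\infty)\|_{L^\infty}\lesssim\epsilon t^{-1/2}. &&\text{(Scattering)}
\end{align*}
To our knowledge, nonlinear inviscid damping was previously known only near shear flows and radial flows. Following Bedrossian, He, Iyer and Wang, we measure Gevrey regularity in physical space, with vector fields adapted to the solution. The main new ingredient is a space-time scaling field, which replaces both the moving frame and the echo multipliers of earlier proofs.
\end{abstract}

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

Let $\Omega\subset\mathbb R^2$ be a bounded domain with smooth boundary. We consider
\begin{equation}\label{euler}
\pa_tU+U\cdot\nabla U+\nabla P=0,\qquad \dv U=0,\qquad U\cdot n|_{\pa\Omega}=0 .
\end{equation}
Write $\nabla^\perp=(-\pa_2,\pa_1)$ and $\{f,g\}=\nabla^\perp f\cdot\nabla g$. Our background is a steady flow $U_*=\nabla^\perp\Psi_*$ of constant vorticity: $\Delta\Psi_*$ is a constant, possibly zero, and $\Psi_*$ is constant on each component of $\pa\Omega$. Let $\cG\omega$ be the solution of $\Delta\psi=\omega$ which vanishes on the outer boundary and is constant, with zero flux, on each inner boundary. Solutions with the same circulations around the holes as $U_*$ take the form $U=\nabla^\perp\Psi$, where
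\begin{equation}\label{vort}
\pa_t\omega+\{\Psi,\omega\}=0,\qquad \Psi=\Psi_*+\cG\omega,\qquad \omega|_{t=1}=\omega_{in}.
\end{equation}
It is convenient to start the clock at $t=1$. Smooth data give global smooth solutions \cite{Kato}.

Let $\cR\subset\Omega$ be a closed ring on which $\nabla\Psi_*\neq0$, foliated by closed streamlines $\{\Psi_*=h\}$, $h_0\le h\le h_1$. Let $\tau(h)$ be the period of $U_*$ on such a streamline. Our assumptions are:
\begin{align}
&\text{Twist: } \tau'(h)\neq0\ \text{ for } h_0\le h\le h_1,\label{twist}\\
&\text{Support: } \supp\omega_{in}\subset\cR,\label{support}\\
&\text{Regularity: } \|\pa^\beta\omega_{in}\|_{L^\infty}\le\epsilon\Lambda^{|\beta|}(|\beta|!)^{p}\ \text{ for all }\beta,\qquad p=\tfrac{25}{24}.\label{reg}
\end{align}

\topic{Linear dynamics:} On $\cR$ there are coordinates $(\theta,v)$, with $\theta\in\T=\mathbb R/2\pi\mathbb Z$ and $v=2\pi/\tau>0$, in which $U_*\cdot\nabla=v\pa_\theta$. The linearization of \eqref{vort} is solved by $\omega=f(\theta-tv,v)$. The vorticity therefore mixes, and the velocity converges at the rate $t^{-1}$, exactly as for the Couette flow.

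\topic{Nonlinear dynamics:} The question is whether this \textbf{inviscid damping} holds for \eqref{vort} itself. Near a shear flow in a straight channel, the limit is again a shear flow, and the Biot--Savart law is diagonal in the Fourier modes along the streamlines. Both facts are lost in a general domain. The shape of the final streamlines is one of the unknowns, and all Fourier modes are coupled.

\subsection{Statement of Main Theorem}

\begin{theorem}\label{thm}
Assume \eqref{twist} and let $\Lambda\ge1$. There are $\epsilon_0,C>0$, depending only on $\Omega,\Psi_*,\cR,\Lambda$, such that the following holds whenever $\omega_{in}$ satisfies \eqref{support} and \eqref{reg} with $\epsilon\le\epsilon_0$. There is a steady solution $U_\infty=\nabla^\perp\Psi_\infty$ of \eqref{euler}, with $\Psi_\infty=\Psi_*+\cG\omega_\infty$ and $\|\omega_\infty\|_{C^{30}}\le C\epsilon$, for which we have:
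\begin{itemize}
\item[(i)] inviscid damping: for all $t\ge1$,
\[
t^2\|\Psi(t)-\Psi_\infty\|_{L^\infty(\Omega)}+t\|U(t)-U_\infty\|_{L^\infty(\Omega)}+t^2\|U(t)\cdot\nabla\Psi_\infty\|_{L^\infty(\Omega)}\le C\epsilon;
\]
\item[(ii)] scattering: on a neighborhood of $\cR$ containing $\supp\omega(t)$ for all $t\geq 1$, there are coordinates $(\theta_\infty,v_\infty)$ with $U_\infty\cdot\nabla=v_\infty\pa_{\theta_\infty}$ and a Lipschitz function $f_\infty$ such that
\[
\|\omega(t)-f_\infty(\theta_\infty-tv_\infty,v_\infty)\|_{L^\infty}\le C\epsilon t^{-1/2}.
\]
\end{itemize}
\end{theorem}

\begin{remark}
The theorem applies in \emph{every} smooth doubly connected domain. Let $F(z)=\sum_{n\in\mathbb Z}c_nz^n$ map a round annulus conformally onto $\Omega$, and take the irrotational flow $\Psi_*=\log|F^{-1}|$. Its period $\tau(h)=2\pi\sum n^2|c_n|^2e^{2nh}$ is strictly convex, so $\tau'$ vanishes on at most one streamline. In particular, $\Omega$ need not be close to a symmetric domain.
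\end{remark}

\begin{remark}
We have not optimized $p$. Near shear flows the sharp Gevrey exponent is $2$, and our proof does not reach it. We prove only finite smoothness of the final state, and we do not treat backgrounds with a large vorticity gradient.
\end{remark}

\subsection{Further Comments on Existing Literature}

\topic{Nonlinear Inviscid Damping:} Bedrossian and Masmoudi \cite{BM} proved asymptotic stability of the Couette flow on $\T\times\mathbb R$. Ionescu and Jia \cite{IJ1} treated the channel, for perturbations supported away from the walls. The theory was extended to monotone shear flows by Ionescu--Jia \cite{IJ2} and Masmoudi--Zhao \cite{MZ}, and to the point vortex in the plane in \cite{IJ3}. Recently, He, Iyer and Zhao \cite{HIZ} allowed perturbations of Couette flow that reach the walls and vanish there to infinite order; their introduction surveys the subject. The need for high regularity is shown in \cite{LZ,DM}. In all of these works the domain and the equilibrium share a one-parameter group of isometries.

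\topic{Equilibria without Symmetry:} The local structure of steady Euler flows in general domains is studied in \cite{CS,CDG}, and \cite{DE} discusses conjectures on their role in the long time dynamics. Mixing of passive scalars by general Hamiltonian flows is estimated in \cite{BCM}. The kinetic counterpart of our problem is Landau damping near inhomogeneous equilibria, for which \cite{FHR} contains a linear result. We know of no earlier nonlinear damping theorem for \eqref{euler} near a flow that is neither parallel nor circular.

\topic{Vector-Field Methods:} The field $\Gamma=\pa_v+t\pa_\theta$ was used for linear problems in \cite{WZZ,CZ}. Our starting point is the work of Bedrossian, He, Iyer and Wang \cite{BHIW} on the Navier--Stokes equations near Couette flow. Near the walls, where Fourier methods break down, they build Gevrey norms from a version of $\Gamma$ adapted to the solution, and they let the cross-stream radius of regularity shrink like $t^{-1}$. We borrow both ideas. Here it is the geometry, rather than viscosity, that obstructs the Fourier method, and a different vector field is needed.

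\subsection{Non-technical Overview of Main Ideas}

This subsection is heuristic and is not used in the proof.

\head{The Moving Frame Fails:} If $\omega\approx f(\theta-tv,v)$, the oscillating part of the stream function is about $t^{-2}|\nabla v|^{-2}\pa_\theta^{-2}\omega$. Without symmetry $|\nabla v|$ depends on $\theta$, and each application of $\Gamma$ to it costs a factor $t$. The nonlinearity passes this loss on to the vorticity. Hence one cannot expect the uniform bounds on $\Gamma^n\omega$ on which the existing proofs rest.

\head{The Scaling Field:} We use instead
\[
S=t\pa_t-v\pa_v ,
\]
an analogue of Klainerman's scaling field \cite{Kl}. It annihilates both $\theta$ and $\theta-tv$, so it is harmless on mixed vorticity and on the fixed geometry. Moreover, $S$-regularity says that $\pa_t=t^{-1}(S+v\pa_v)$ is small on slowly oscillating functions. For these the equation reduces to $v\pa_\theta\omega\approx0$. Since $v>0$, this forces the stream function to decay.

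\head{Echoes:} The last argument loses an $S$-derivative. At order $n$ we therefore use it only in a small dose $\rho_n$, which adds a damping term $\rho_nv|\pa_\theta|$ to the equation; see \eqref{damped}. The price is paid by the decreasing Gevrey radius. The nonlinearity is two derivatives of a quadratic expression in the velocity, so this weak damping closes an estimate in $H^{-2}$. No critical times have to be located.

\head{Finding the Final Streamlines:} We work on successive intervals $[T,KT]$. On each one, the coordinates are built from the time average of $\Psi$ over $[T/2,T]$; averaging turns $S$-regularity into ordinary regularity. Each step costs a fixed factor of the Gevrey radius, independent of $K$. For $K$ large the radius thus decays like a tiny power of $t$, and the estimates are arranged to be insensitive to this loss. Finally, a normal form in the spirit of \cite{Sh} shows that the first eight derivatives do not grow.

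\section{Bootstraps, Norms, and Outline of Main Proof}

Put $\sigma=p-1=\frac1{24}$ and $\brak n=1+n$. The constants $c,C$ and those implied by $\lesssim$ depend only on $\Omega,\Psi_*,\cR,\Lambda$. Those written $C_K$ or implied by $\lk$ may also depend on a large number $K$. Parameters are chosen in the order: $K$ large, $A$ large, $T_0$ large, $\ve$ small.

\subsection{Preparatory Objects \& Definitions}

\head{Gevrey Classes:} For $R\ge1$, $0\le m\le30$ and a norm $\mathcal X$ (the supremum norm if omitted), set
\[
[f]_{m,R;\mathcal X}=\sup_\beta\frac{\|\pa^\beta f\|_{\mathcal X}}{R^{(|\beta|-m)_+}(|\beta|!)^p}.
\]
The first $m$ derivatives carry no power of $R$.

\begin{lemma}\label{calc}
Let $m\ge1$. The following hold with constants independent of $R$.
\begin{itemize}
\item[(a)] $[fg]_{m,CR;\mathcal X}\lesssim[f]_{m,R}[g]_{m,R;\mathcal X}$ for any Lebesgue norm $\mathcal X$.
\item[(b)] If $[d\Phi]_{m-1,R}\lesssim1$ and $g\mapsto g\circ\Phi$ is bounded from $\mathcal X$ to a Lebesgue norm $\mathcal X'$, then $[f\circ\Phi]_{m,CR;\mathcal X'}\lesssim[f]_{m,R;\mathcal X}$. If $\Phi$ is a diffeomorphism with $|(d\Phi)^{-1}|\lesssim1$, then $[d(\Phi^{-1})]_{m-1,CR}\lesssim1$.
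\item[(c)] If the values of $f$ are invertible operators between Banach spaces and $[f]_{m,R}+\sup\|f^{-1}\|\lesssim1$, then $[f^{-1}]_{m,CR}\lesssim1$.
\end{itemize}
\end{lemma}
\begin{proof}
For $R=1$ these are the classical stability properties of Gevrey classes, which follow from the Leibniz and Fa\`a di Bruno formulas; see \cite{Ya}. Up to replacing $R$ by $CR$, the bound $[f]_{m,R}\lesssim1$ says that $(\pa^\beta f)(\cdot/R)$ is bounded in a fixed Gevrey class for each $|\beta|\le m$. Expand the derivatives of order at most $m$ of the product, composition or inverse by the chain rule. Then apply the case $R=1$ to each factor in the rescaled variable, with $R\Phi(\cdot/R)$ in place of $\Phi$.
\end{proof}

\head{Coordinates:} Since $\Psi_*$ is analytic in $\Omega$, it has analytic coordinates $(\theta_*,v_*)$ near $\cR$ with $U_*\cdot\nabla=v_*\pa_{\theta_*}$. Fix intervals $I_0\Subset I_1\Subset I_2\Subset I_3\Subset(0,\infty)$ such that $\cR=\{v_*\in I_0\}$, the interval $I_1$ is the $2d_0$-neighborhood of $I_0$, and these coordinates cover a neighborhood of $\T\times\overline{I_3}$.

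\begin{lemma}\label{chart}
Let $\bo$ be supported in $\{v_*\in I_2\}$, with $[\bo]_{30,R}\le c$, and let $\bP=\Psi_*+\cG\bo$. There is a chart $(\theta,v)$, close to $(\theta_*,v_*)$ and covering $\T\times I_3$, in which
\begin{equation}\label{bracket}
\{\bP,\cdot\}=v\pa_\theta,\qquad\{f,g\}=\mu(v)(\pa_vf\,\pa_\theta g-\pa_\theta f\,\pa_vg).
\end{equation}
The chart and its inverse are bounded in $[\cdot]_{29,CR}$. The charts associated with $\bo$ and $\bo'$ differ by at most $C[\bo-\bo']_{30,R}$ in $[\cdot]_{28,CR}$.
\end{lemma}
\begin{proof}
The function $\cG\bo$ is the Newtonian potential of $\bo$ plus a harmonic function. Hence $[\cG\bo]_{30,CR}\lesssim[\bo]_{30,R}$ on a fixed compact subset of $\Omega$. So $(\theta_*,h=\bP)$ are coordinates. Let $\jmath\,d\theta_*dh$ be the area element, so that $\{\bP,\cdot\}=\jmath^{-1}\pa_{\theta_*}$, and put
\[
v(h)=2\pi\Big/\int_0^{2\pi}\jmath\,d\theta_*,\qquad\theta=v(h)\int_0^{\theta_*}\jmath .
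\]
By \eqref{twist}, $|v'(h)|\ge c$. This gives \eqref{bracket} with $\mu=vv'(h)$, and Lemma \ref{calc} gives the bounds. For the last claim let $M=[\bo-\bo']_{30,R}$. Apply the construction to $\bo+cyM^{-1}(\bo'-\bo)$, with $|y|\le2$ as an additional variable, and integrate the $y$-derivative of the chart from $0$ to $M/c$.
\end{proof}

\head{Cutoffs and Averages:} Fix Gevrey-$p$ functions $\chi_0(v),\chi(v)$ with $\chi_0=1$ on $I_1$, $\chi=1$ near $\supp\chi_0$, and $\supp\chi\subset I_2$. Fix a Gevrey-$p$ function $\vartheta\ge0$ supported in $(\frac12,1)$ with integral one, and let $\cA_Tf=\int\vartheta(r)f(rT)\,dr$.

For a given $T$ we put $\bo=\cA_T\omega$ and $\bP=\cA_T\Psi$, and we work in the chart of $\bP$. The unknowns are
\begin{gather*}
\zeta=\omega-\bo,\qquad\psi=\chi(\Psi-\bP)=\cE\zeta,\qquad\cE:=\chi\cG\chi,\\
w=t^2\zeta,\qquad\phi=t^2\psi,\qquad\Xi=(\phi,\ \pa_\theta\phi,\ t^2\pa_t\psi,\ t\pa_v\psi).
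\end{gather*}
The vorticity will remain supported in $\{v\in I_1\}$, so that $\zeta=\chi_0\Delta\psi$. The spaces $L^2$ and $H^q$ are those of $\T\times\mathbb R$ with measure $d\theta\,dv$, while $\nabla$, $\dv$ and $\Delta$ are the Euclidean operators of $\Omega$. Time integrals in norms use the measure $dt/t$. We write $P_0$ for the average in $\theta$, and $f_{\neq}=f-P_0f$.

\head{Adapted Vector Fields:} Let $\kappa=1/\log(2K)$, $D=\pa_t+v\pa_\theta$, $\Gamma=\pa_v+t\pa_\theta$, and
\[
Z_1=\pa_\theta,\qquad Z_2=\kappa^2t^{-1}\pa_v,\qquad Z_3=S=t\pa_t-v\pa_v .
\]
The $Z_i$ commute, because they are the coordinate fields of $(\theta,\ \kappa^{-2}tv,\ \log t)$. For time-dependent functions, $[\cdot]_{m,R;\mathcal X}$ always refers to these derivatives. We write $f_\al=Z^\al f/\al!$ and $n=|\al|$. Direct computation gives
\begin{equation}\label{comm}
v\Gamma=tD-S,\qquad(tDf)_\al=tDf_\al+\al_2f_\al+\kappa^2(\al_1+1)f_{\al+e_1-e_2},
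\end{equation}
where the last term is absent if $\al_2=0$. Equation \eqref{vort} reads $D\omega+\{\psi,\omega\}=0$, that is,
\begin{equation}\label{main}
tD\omega+b_1Z_1\omega+b_2Z_2\omega=0,\qquad b_1=\mu\,t\pa_v\psi,\quad b_2=-\kappa^{-2}\mu\,\pa_\theta\phi .
\end{equation}

\subsection{Induction Hypothesis and Main Proposition}

Let $\beta_T=2-T^{-1/4}$. We say that $\mathbf H(T,R)$ holds if
\begin{equation}\label{H1}
[\bo]_{30,R}\le\beta_T\ve,\qquad[\{\bP,\bo\}]_{20,R}\le\ve/T
\end{equation}
in Cartesian coordinates, and if on the time interval $[T/2,T]$
\begin{gather}
[\omega]_{8,R;L^\infty L^2}\le\beta_T\ve,\qquad\supp\omega\subset\{\operatorname{dist}(v,I_0)\le\beta_Td_0\},\label{H2}\\
[\Xi]_{8,R;L^2L^2}+[\Xi]_{4,R}+[\omega]_{4,R}\le A\ve.\label{H3}
\end{gather}

\begin{proposition}\label{step}
There is $C_*$, independent of $K$, with the following property. For $K$ large there are $A$, $T_0$ and $\ve_0$ such that, if $T\ge T_0$, $\ve\le\ve_0$ and $1\le R\le T^{1/200}$, then $\mathbf H(T,R)$ implies $\mathbf H(KT,C_*R)$. Moreover, on $[T,KT]$,
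\begin{equation}\label{out}
[\omega]_{8,CR;L^\infty L^2}\lesssim\ve,\qquad[\Xi]_{8,CR;L^2L^2}+[\Xi]_{4,CR}+[\omega]_{4,CR}\lk\ve .
\end{equation}
\end{proposition}

We assume the hypotheses of this proposition through Section \ref{sec:renew}.

\subsection{Energy Functionals and Bootstraps}

Let $\lambda=c/R$ with $c$ small. For $T/2\le t\le KT$ define
\[
a_n(t)=\lambda^{(n-8)_+}\,(n!)^{-\sigma}\,(2t/T)^{-\kappa(n+1)},
\]
and note that $(2t/T)^{\kappa}\le e$. Fix an integer $N$, as large as we wish in terms of $T$; no constant will depend on it. On a time interval $J$ set
\[
\|f\|_{j;q}=\sum_{|\al|\le N}\brak n^j\|a_nf_\al\|_{L^2H^q},\qquad
\|f\|^{(\ell)}_{\mathcal X}=\sum_{|\al|\le N-\ell}\brak n^{-\ell}\|a_{n+\ell}f_\al\|_{\mathcal X}.
\]
We abbreviate $\|f\|_j=\|f\|_{j;0}$ and $\|f\|_\flat=\|f\|^{(4)}_{L^\infty L^\infty}$. The index $\ell$ counts lost derivatives:
\begin{equation}\label{loss}
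\|f\|^{(\ell+1)}_{\mathcal X}+\|Z_if\|^{(\ell+1)}_{\mathcal X}\lesssim\|f\|^{(\ell)}_{\mathcal X}.
\end{equation}
Our two functionals are
\[
X_J=\|\omega\|_{1/2}+\|\Xi\|_0,\qquad Y_J=\|\omega\|_\flat+\|\Xi\|_\flat .
\]
For $T'\in[T,KT]$, the bootstrap hypotheses are
\begin{equation}\label{boot}
\cN:=\ve+X_{[T/2,T']}+Y_{[T/2,T']}\le A^2\ve,\qquad\supp\omega(t)\subset\{v\in I_1\}\ \text{ for }T\le t\le T'.
\end{equation}

\subsection{Sub-Propositions and Architecture of the Proof}

Assume \eqref{boot}. In the first three statements, the norms on the left are taken over $[T,T']$.

\begin{proposition}[Section \ref{sec:vort}]\label{pvort}
$\|\omega\|^{(0)}_{L^\infty L^2}+\kappa^{1/2}\|\omega\|_{1/2}\le C\ve+C_K\cN^2$.
\end{proposition}

\begin{proposition}[Section \ref{sec:vort}]\label{pzero}
$\|P_0w\|_{1/4;-2}+\|t^2\{\bP,\bo\}\|_{1/4;-2}\lk\cN^2+T^{-1}\cN$.
\end{proposition}

\begin{proposition}[Section \ref{sec:damp}]\label{pdamp}
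$\|\Xi\|_0\lk\ve+\cN^2+T^{-1/4}A^2\ve$.
\end{proposition}

\begin{proposition}[Section \ref{sec:point}]\label{ppoint}
If $J\subset[T/2,T']$ is an interval containing some $[t,2t]$, then $Y_J\lk X_J+\ve$.
\end{proposition}

\begin{proof}[Closing the bootstrap, and proof of \eqref{out}]
The sums are finite and the solution is smooth, so $\cN$ is continuous in $T'$. At $T'=T$, \eqref{H2} and \eqref{H3} give $\cN\lk A\ve$. Under \eqref{boot}, Propositions \ref{pvort} and \ref{pdamp} give $X_{[T,T']}\lk\ve$, provided that $T_0^{1/4}\ge A^2$ and $A^4\ve\le1$. Proposition \ref{ppoint} on $[T/2,T']$ then gives $\cN\le C_KA\ve\le\frac12A^2\ve$.

Along a particle path $|\dot v|=|\mu\pa_\theta\psi|\lesssim\cN t^{-2}$, so the support moves by at most $C\cN/T$. Hence \eqref{boot} holds up to $T'=KT$. Now Proposition \ref{ppoint} on $[T,KT]$ gives $Y_{[T,KT]}\lk\ve$. Letting $N\to\infty$ yields \eqref{out}. The first constant there is independent of $K$ by Proposition \ref{pvort}.
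\end{proof}

The proof of Proposition \ref{step} is completed in Section \ref{sec:renew}, and Theorem \ref{thm} is deduced in Section \ref{sec:end}.

\section{Product and Elliptic Bounds}

\begin{lemma}\label{prod}
For $0\le j\le\frac12$ we have $\|fg\|_j\lesssim\|f\|_j\|g\|_\flat+\|f\|_\flat\|g\|_j$, and $\|fg\|_\flat\lesssim\|f\|_\flat\|g\|_\flat$. Moreover,
\begin{equation}\label{quasi}
\sum_{|\al|\le N}\brak n^{-1/2}\big\|a_n\big((fZ_lg)_\al-fZ_lg_\al\big)\big\|_{L^2L^2}\lesssim\|f\|_\flat\|g\|_{1/2}+\|f\|_0\|g\|_\flat .
\end{equation}
\end{lemma}
\begin{proof}
We claim that
\begin{equation}\label{weights}
a_{i+i'-1}\lesssim\brak i^{-5}a_{i+4}\,a_{i'}\qquad(1\le i\le i').
\end{equation}
For the powers of $\lambda$ we need $(i+i'-9)_+\ge(i-4)_++(i'-8)_+$. This is clear if $i\le4$. If $i\ge5$ then $i'\ge5$, and it follows from $i'-5\ge(i'-8)_+$. For the factorials, use $i!\,i'!/(i+i'-1)!\le i\,2^{1-i}$. The time factors cost a constant, and the claim follows.

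Since $a_n$ decreases in $n$, we also have $a_{i+i'}\lesssim\brak i^{-5}a_{i+4}a_{i'}$ for $0\le i\le i'$. Now $(fg)_\al=\sum_{\gamma\le\al}f_\gamma g_{\al-\gamma}$. Placing the factor of lower order in $L^\infty$ proves the first two estimates.

The expression in \eqref{quasi} is the sum over $0\ne\gamma\le\al$ of $\gamma'_lf_\gamma g_{\gamma'}$, where $\gamma'=\al-\gamma+e_l$. Here $|\gamma|+|\gamma'|=n+1$ and both orders are at least one, so \eqref{weights} applies. If $|\gamma|\le|\gamma'|$, we use $\brak n^{-1/2}\gamma_l'\le\brak{|\gamma'|}^{1/2}$. Otherwise $\gamma'_l$ is absorbed by the spare power of $\brak i$ in \eqref{weights}.
\end{proof}

Call an operator $\cT$ between spaces of functions of $(\theta,v)$ \emph{admissible of size $M$} if
\[
(\cT f)_\al=\sum_{\gamma\le\al}\cT_\gamma f_{\al-\gamma},\qquad\|\cT_\gamma\|\le M(CR)^{(|\gamma|-10)_+}(|\gamma|!)^\sigma .
\]
If the constant in $\lambda=c/R$ is small, then
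\begin{equation}\label{adm}
a_{|\gamma|}\big(\|\cT_\gamma\|+\|\cT_{\gamma+e_1}\|\big)\lesssim M4^{-|\gamma|}.
\end{equation}
Since $a_{i+i'}\lesssim a_ia_{i'}$, both $\cT$ and $[\pa_\theta,\cT]$ are then bounded by $CM$ in all of our norms.

By Lemma \ref{calc}, multiplication by a function $f(\theta,v)$ is admissible of size $C[f]_{15,CR}$ on $L^\infty$ and on $H^q$, $|q|\le3$. This covers the cutoffs and the coefficients of the Euclidean metric. By \eqref{H1} it also covers $\bo$, $\pa_v\bo$ and $T\pa_\theta\bo=T\{\bP,\bo\}/v$, with size $C\ve$. Fixed Gevrey functions of $t/T$ are admissible of size $C_K$. As $t^{-1}\pa_v$ and $t^{-1}\Gamma$ commute with the $Z_i$, we may therefore move $\pa_v$, $\Gamma$ and powers of $t$ across $Z^\al$ inside our norms, at the cost of a factor $C_K$. We do so without comment.

The domain enters the proof through the next lemma.

\begin{lemma}\label{ell}
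The operator $\cE:H^q\to H^{q+2}$ is admissible of size $C$ for $-3\le q\le1$. So is $(1-\chi)\cG\chi_0:H^{-2}\to W^{1,\infty}(\T\times I_3)$.
\end{lemma}
\begin{proof}
Let $\tilde\chi$ be a Gevrey cutoff supported in $I_3$ and equal to one near $\overline{I_2}$. For small $y\in\mathbb R^3$, define a diffeomorphism of $\Omega$, equal to the identity outside the chart, by
\[
\Phi_y(\theta,v)=(\theta,v)+\tilde\chi(v)\big(y_1,\ e^{-y_3}(v+y_2)-v\big).
\]
Let $\Delta_y$, $\cG_y$, $\cE_y$ be the conjugates of $\Delta$, $\cG$, $\cE$ by $f\mapsto f\circ\Phi_y$. For $q=0,1$, the operator $\Delta_y$ is an isomorphism from the subspace of $H^{q+2}(\Omega)$ satisfying the boundary conditions onto $H^q(\Omega)$, with inverse $\cG_y$. By Lemma \ref{chart}, $[\Delta_y]_{20,CR}\lesssim1$ as a function of $y$. Lemma \ref{calc}(c) gives the same bound for $\cG_y$, and hence for $\cE_y$.

Since $\cG$ is symmetric, the adjoint of $\cE_y$ is $\cE_y$ conjugated by a Jacobian. The bound thus extends to $q=-2,-3$ by duality, and to intermediate $q$ by interpolation. On $\T\times I_2$, the spatial part of the flow of the $Z_i$ is $\Phi_y$, with $y_2$ multiplied by $\kappa^2/t\le1$. The Leibniz rule gives the claim with $\cE_\gamma=(\kappa^2/t)^{\gamma_2}\pa_y^\gamma\cE_y|_{y=0}/\gamma!$.

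The second claim holds because the Green function is analytic off the diagonal, and the supports of $1-\chi$ and $\chi_0$ are separated.
\end{proof}

We record two consequences, valid on any $J\subset[T/2,T']$. First, $\|\psi\|_{1/2;2}\lk\|\omega\|_{1/2}+\ve$. Interpolating for each $\al$ and using Cauchy--Schwarz,
\begin{equation}\label{interp}
\|t\psi\|_{1/4;1}\lk\|\phi\|_0^{1/2}\big(\|\omega\|_{1/2}+\ve\big)^{1/2}\lk X_J+\ve .
\end{equation}
Second, $\zeta\nabla\psi=\chi_0\big(\dv(\nabla\psi\otimes\nabla\psi)-\frac12\nabla|\nabla\psi|^2\big)$ and $\{\psi,\zeta\}=\dv(\zeta\nabla^\perp\psi)$. Lemma \ref{prod} and \eqref{interp} then give
\begin{equation}\label{stress}
\|t^2\zeta\nabla\psi\|_{1/4;-1}+\|t^2\{\psi,\zeta\}\|_{1/4;-2}\lk(X_J+\ve)Y_J .
\end{equation}

\section{Vorticity and Mean Flow Estimates}\label{sec:vort}

\subsection{Proof of Proposition \ref{pvort}}

Apply $Z^\al/\al!$ to \eqref{main}. By \eqref{comm}, the function $f=a_n\omega_\al$ satisfies
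\[
\big(tD+b_1Z_1+b_2Z_2+\kappa\brak n+\al_2\big)f=-\kappa^2(\al_1+1)a_n\omega_{\al+e_1-e_2}-a_n\mathcal C_\al,
\]
where $\mathcal C_\al=\sum_{l=1,2}\big((b_lZ_l\omega)_\al-b_lZ_l\omega_\al\big)$. With respect to $d\theta\,dv$, the field $b_1Z_1+b_2Z_2$ has divergence $-t\mu'\pa_\theta\psi=O(\cN)$. Let $E_\al=\|f\|_{L^\infty L^2}+(\kappa\brak n)^{1/2}\|f\|_{L^2L^2}$. The $L^2$ energy inequality gives
\[
E_\al\le C\|f(T)\|_{L^2}+C\kappa E_{\al+e_1-e_2}+C_K\cN\|f\|_{L^2L^2}+C_K\brak n^{-1/2}\|a_n\mathcal C_\al\|_{L^2L^2}.
\]
Sum over $|\al|\le N$. The first term contributes $C\ve$, by \eqref{H2}. The second is absorbed, since $\kappa$ is small. The last two contribute $C_K\cN^2$, by \eqref{quasi}. \qed

\subsection{Proof of Proposition \ref{pzero}}

By \eqref{bracket}, $\pa_tP_0\zeta=-\mu\pa_vP_0(\psi\,\pa_\theta\omega)$. As it stands this is only $O(t^{-2})$ in $H^{-2}$, one power short of what we need. However, the leading part is a time derivative, as in the pseudo-energy identities of wave--mean flow theory \cite{AM}. Indeed, substitute $v\pa_\theta\omega=-\pa_t\zeta-\{\psi,\omega\}$. Where $\chi=1$ we have
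\[
\psi\,\pa_t\zeta=\pa_t\big(\psi\zeta+\tfrac12|\nabla\psi|^2\big)-\dv(\pa_t\psi\nabla\psi),\qquad\psi\{\psi,\omega\}=\dv(\omega\psi\nabla^\perp\psi).
\]
With $\mathcal Lf=\mu\pa_v(v^{-1}\chi_0P_0f)$, we obtain
\begin{equation}\label{pseudo}
\pa_t(P_0\zeta-Q_1)=Q_2,\quad Q_1=\mathcal L\big(\psi\zeta+\tfrac12|\nabla\psi|^2\big),\quad Q_2=\mathcal L\dv\big(\omega\psi\nabla^\perp\psi-\pa_t\psi\nabla\psi\big).
\end{equation}
On any $J\subset[T/2,T']$, Lemma \ref{prod} and \eqref{interp} give
\begin{equation}\label{Q}
\|t^2Q_1\|_{0;-1}+\|t^2Q_1\|_{1/4;-2}+\|t^3Q_2\|_{0;-2}\lk(X_J+\ve)Y_J .
\end{equation}
For the middle term we wrote $\psi\zeta=\dv(\psi\nabla\psi)-|\nabla\psi|^2$.

Let $\Theta(t)=\int_0^{t/T}\vartheta$. Since $\cA_T\zeta=0$, multiplying \eqref{pseudo} by $\Theta$ and integrating yields
\[
P_0\zeta(t)=Q_1(t)+\int_{T/2}^t(\Theta Q_2-\Theta'Q_1)\,dt'\qquad(t\ge T).
\]
Next, write \eqref{vort} as
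\begin{equation}\label{zeta}
D\zeta+\{\bP,\bo\}+\{\psi,\bo\}+\{\psi,\zeta\}=0 .
\end{equation}
Applying $\cA_T$, which annihilates $\zeta$ and $\psi$, gives
\begin{equation}\label{defect}
\{\bP,\bo\}=-\cA_T\big(\pa_t\zeta+\{\psi,\zeta\}\big)=\int_{T/2}^t\big(\Theta''\zeta-\Theta'\{\psi,\zeta\}\big)\,dt'\qquad(t\ge T).
\end{equation}
If $f$ vanishes near $t=T/2$, then $\mathcal If=\int_{T/2}^tf\,dt'/t'$ satisfies
\[
a_n(t)(\mathcal If)_\al(t)=\int_{T/2}^t(t'/t)^{\kappa\brak n+\al_2}\,a_n(t')f_\al(t')\,\frac{dt'}{t'} .
\]
By Young's inequality, $\|\mathcal If\|_{1;q}\le\kappa^{-1}\|f\|_{0;q}$ on $[T/2,T']$. Apply this to the two integrals above. The terms containing $Q_1$, $Q_2$ and $\{\psi,\zeta\}$ contribute $C_K\cN^2$, by \eqref{Q} and \eqref{stress}. The term $\Theta''\zeta$ contributes $C_KT^{-1}\|w\|_{0;-2}\lk T^{-1}\cN$. \qed

\section{Damping Estimates}\label{sec:damp}

In this section we prove Proposition \ref{pdamp}. All time norms are over $[T,T']$.

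\subsection{The damped equation}

By \eqref{zeta} and \eqref{bracket},
\begin{equation}\label{weq}
tDw=2w+T(\pa_\theta\cT w+G),\qquad\cT=\tfrac tT\,\mu\,\pa_v\bo\ \cE,
\end{equation}
where
\[
G=-\tfrac tT\Big(t^2\{\bP,\bo\}+\mu\pa_v\big(t\psi\cdot t\pa_\theta\bo\big)+t^2\{\psi,\zeta\}\Big).
\]
The operator $\cT:H^q\to H^{q+2}$ is admissible of size $C_K\ve$. Proposition \ref{pzero}, \eqref{interp} and \eqref{stress} give
\begin{equation}\label{G}
\|G\|_{1/4;-2}+\|P_0w\|_{1/4;-2}\lk\cN^2+T^{-1}\cN .
\end{equation}
By \eqref{comm} we have $tDw_\al=F_\al$, with
\[
F_\al=(2-\al_2)w_\al-\kappa^2(\al_1+1)w_{\al+e_1-e_2}+T(\pa_\theta\cT w+G)_\al .
\]
Since $t\pa_t=S+v\pa_v$, the same equation can be written without a time derivative:
\[
tv\pa_\theta w_\al=F_\al-(\al_3+1)w_{\al+e_3}-v\pa_vw_\al .
\]
Let $(k,\xi)$ be dual to $(\theta,v)$, let $|k,\xi|=(k^2+\xi^2)^{1/2}$, and identify multipliers with their symbols. Put $\mathsf H=-i\operatorname{sgn}k$, so that $\mathsf H\pa_\theta=|k|$. Apply $\rho_n\mathsf H$ to the second form of the equation and add it to the first:
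\begin{equation}\label{damped}
\big(t\pa_t+tv\pa_\theta+\rho_ntv|k|\big)w_\al=(1+\rho_n\mathsf H)F_\al-\rho_n\mathsf H\big((\al_3+1)w_{\al+e_3}+v\pa_vw_\al\big).
\end{equation}
With a small constant $\rho_0$, we choose
\[
\rho_n=\rho_0\brak n^{-2\sigma},\qquad\delta_n=\rho_0\rho_n,\qquad M_n=\mathbf 1_{k\ne0}\,\frac{e^{\arctan(\xi/k)}}{1+\delta_n^2|k,\xi|^2}.
\]
The numerator is the bounded weight familiar from linear inviscid damping \cite{Zi}. Note that $\rho_n^{-3}\lesssim\brak n^{1/4}$, and that
\begin{equation}\label{Mn}
\|f_{\neq}\|_{H^{-2}}\lesssim\|M_nf\|_{L^2}\lesssim\rho_n^{-2}\|f\|_{H^{-2}} .
\end{equation}
We shall also use the equivalence
\begin{equation}\label{Kf}
\big\|(1+\delta^2|k,\xi|^2)^{-1}f\big\|_{H^q}\approx\inf_{f=f_1+f_2}\big(\|f_1\|_{H^q}+\delta^{-2}\|f_2\|_{H^{q-2}}\big).
\end{equation}
It shows that operator bounds which hold on both $H^q$ and $H^{q-2}$ persist, uniformly in $\delta\le1$, when this multiplier is inserted on both sides.

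\begin{lemma}\label{coer}
Let $f$ be supported in $\T\times I_1$ and $g=|k|^{1/2}M_nf$. If $\rho_0$ is small, then
\[
\operatorname{Re}\big\langle|k|^{1/2}M_n(v\pa_\theta+\rho_nv|k|)f,\,g\big\rangle\gtrsim\rho_n\big\||k|^{1/2}g\big\|_{L^2}^2+\Big\|\frac{k}{|k,\xi|}g\Big\|_{L^2}^2 .
\]
\end{lemma}
\begin{proof}
Fix $k\ne0$. On the Fourier side $v\pa_\theta$ is $-k\pa_\xi$. Its contribution is therefore
\[
\int k\,\pa_\xi(\log M_n)|\hat g|^2\,d\xi\ge\int\Big(\frac{k^2}{|k,\xi|^2}-\delta_n|k|\Big)|\hat g|^2\,d\xi .
\]
In the other term, replace $v$ by a smooth function $\tilde v\ge c$ which equals $v$ on $I_1$ and equals one outside a compact set. Let $B=\delta_n+|k||k,\xi|^{-2}$. Then $|\pa_\xi M_n|\le BM_n$, and $BM_n$ changes by at most a factor $C(1+|\xi-\xi'|)^4$ between $\xi$ and $\xi'$. Young's inequality gives $\|[M_n,\tilde v]f\|_{L^2}\lesssim\|BM_nf\|_{L^2}$. This term thus contributes at least
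\[
\rho_n|k|(c-C\delta_n)\|g\|_{L^2}^2-C\rho_n\Big\|\frac k{|k,\xi|}g\Big\|_{L^2}\|g\|_{L^2}.
\]
For small $\rho_0$, all negative terms are absorbed.
\end{proof}

\subsection{Proof of Proposition \ref{pdamp}}

Let $g_\al=a_n|k|^{1/2}M_nw_\al$. With $\|\cdot\|$ denoting the $L^2L^2$ norm, define
\[
\Pi_\al^2=\big\||k|^{1/2}g_\al\big\|^2+\frac{\kappa\brak n}{T\rho_n}\|g_\al\|^2+\frac1{\rho_n}\Big\|\frac k{|k,\xi|}g_\al\Big\|^2,\qquad W_\al=T^{-2}\|a_nw_\al\| .
\]
By Proposition \ref{pvort},
\begin{equation}\label{W}
\sum_{|\al|\le N}\brak n^{1/2}W_\al\lk\ve+\cN^2 .
\end{equation}
For $|\al|<N$, apply $a_n|k|^{1/2}M_n$ to \eqref{damped}, pair with $g_\al$, integrate in time and divide by $T\rho_n$. By Lemma \ref{coer}, $c\Pi_\al^2$ is bounded by $(T\rho_n)^{-1}\|g_\al(T)\|_{L^2}^2$ plus the contributions of the right-hand side of \eqref{damped}. A term $f$ there contributes at most $(T\rho_n)^{-1}\|a_nM_nf\|\Pi_\al$, although for some terms we need better.

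\vspace{1mm}\noindent\underline{Shear commutators.} The term with $-\al_2w_\al$ has a good sign, because $\mathsf H$ is skew. By the second part of $\Pi$, the term with $w_{\al+e_1-e_2}$ contributes at most $C\kappa\Pi_{\al+e_1-e_2}\Pi_\al$.

\vspace{1mm}\noindent\underline{The lost $S$-derivative.} We have $M_n\le M_{n+1}$ and $a_n\lesssim R\brak n^\sigma a_{n+1}$. Hence the term with $w_{\al+e_3}$ contributes at most
\[
CT^{-1}R\brak n^{1+\sigma}\|g_{\al+e_3}\|\|g_\al\|\lk R\min\big(T^{-1}\brak n^{1+\sigma},\ \brak n^{-\sigma}\big)\,\Pi_{\al+e_3}\Pi_\al .
\]
The two options come from the first and second parts of $\Pi$. Use the first for $n\le T^{1/2}$ and the second otherwise. The coefficient is then at most $C_KRT^{-\sigma/2}\le C_KT^{-1/100}$.

\vspace{1mm}\noindent\underline{Lower order terms.} By \eqref{Kf} and Cauchy--Schwarz, for $f$ supported in $\T\times I_1$,
\[
\|M_nv\pa_vf\|\lesssim\|M_n\pa_vf\|\lesssim\rho_n^{-1}\|M_nf\|^{1/2}\|f\|^{1/2}.
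\]
Trivially $\|M_nf\|\lesssim\|M_nf\|^{1/2}\|f\|^{1/2}$ as well. So the terms with $v\pa_vw_\al$ and $2w_\al$ contribute at most $C\rho_n^{-1}W_\al^{1/2}\Pi_\al^{3/2}$.

\vspace{1mm}\noindent\underline{Sources.} By \eqref{Mn}, the terms with $G$ and $\cT P_0w$ contribute at most $C\Sigma_\al\Pi_\al$, where
\[
\Sigma_\al=\rho_n^{-3}\|a_nG_\al\|_{L^2H^{-2}}+\rho_n^{-1}\|a_n(\pa_\theta\cT P_0w)_\al\| .
\]
Since $\pa_\theta\cT P_0w=[\pa_\theta,\cT]P_0w$, the estimate \eqref{G} gives $\sum\Sigma_\al\lk\cN^2+T^{-1}\cN$.

\vspace{1mm}\noindent\underline{The nonlocal term.} We pair $\pa_\theta\cT w_{\neq}$ with the third part of $\Pi$. As $|k|^{1/2}\le|k|$, it contributes at most
\[
C\rho_n^{-1/2}\big\||k,\xi|\,a_nM_n\pa_\theta(\cT w_{\neq})_\al\big\|\,\Pi_\al .
\]
Write $\pa_\theta\cT_\gamma=\cT_\gamma\pa_\theta+(\gamma_1+1)\cT_{\gamma+e_1}$. These operators map $H^{-1}\to H^1$ and $H^{-3}\to H^{-1}$. By \eqref{Kf} and \eqref{adm}, the factor multiplying $\Pi_\al$ is at most
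\[
C_K\ve\sum_{\gamma\le\al}3^{-|\gamma|}\rho_n^{-1/2}\Big\|\frac k{|k,\xi|}a_{n-|\gamma|}M_nw_{\al-\gamma}\Big\|\lk\ve\sum_{\gamma\le\al}2^{-|\gamma|}\Pi_{\al-\gamma}.
\]
In the last step we used $\rho_n^{-1/2}M_n\le\brak i\rho_{n-i}^{-1/2}M_{n-i}$.

\vspace{1mm}\noindent\underline{Summation.} Collecting these bounds and using Young's inequality, we find for $|\al|<N$
\begin{align*}
\Pi_\al\le{}&C\kappa\Pi_{\al+e_1-e_2}+C_KT^{-1/100}\Pi_{\al+e_3}+C_K\ve\sum_{\gamma\le\al}2^{-|\gamma|}\Pi_{\al-\gamma}\\
&+C(T\rho_n)^{-1/2}\|g_\al(T)\|_{L^2}+C\rho_n^{-2}W_\al+C\Sigma_\al .
\end{align*}
Recall that $w=\chi_0\Delta\phi$. By \eqref{Mn} and the pointwise bounds in \eqref{H3}, the initial terms sum to at most $C_KT^{-1/2}R^4A\ve$. For $|\al|=N$ we use the trivial bound $\Pi_\al\lk(NT)^3W_\al$.

Multiply by $e^{-n/T^4}$ and sum over $|\al|<N$. The first line is absorbed, apart from the terms of order $N$. These are controlled by \eqref{W}, once $N$ is so large that $e^{-N/T^4}(NT)^3\le1$. Therefore
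\[
\sum_{|\al|<N}e^{-n/T^4}\Pi_\al\lk\mathcal B:=\ve+\cN^2+T^{-1/4}A^2\ve .
\]
For $n\le T^4$ we have $\|a_n\pa_\theta w_\al\|_{L^2H^{-2}}\lesssim e^{-n/T^4}\Pi_\al$. For $n>T^4$ the same norm is at most $T^2W_\al\le\brak n^{1/2}W_\al$. Together with \eqref{G} and \eqref{W}, this shows
\[
\|\pa_\theta w\|_{0;-2}+\|w\|_{0;-2}\lk\mathcal B .
\]
By \eqref{weq}, the same bound holds for $t^2\pa_t\zeta=\frac Tt(\pa_\theta\cT w+G)-v\pa_\theta w$. Lemma \ref{ell} now controls the first three components of $\Xi$, and \eqref{interp} controls the fourth. \qed

\section{Pointwise Estimates}\label{sec:point}

The ordinary Sobolev inequality would lose a factor $t^{1/2}$, since $\pa_v$ costs a factor $t$. We avoid this loss by recovering one $\Gamma$-derivative from the equation.

\begin{proof}[Proof of Proposition \ref{ppoint}]
We say that a quantity is \emph{controlled} if it is at most $C_K(X_J+\ve)$. Recall that $Y_J\le1$.

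\vspace{1mm}\noindent\textbf{Step \# 1: One $\Gamma$-derivative.} We have
\begin{equation}\label{divform}
t^2\{\psi,\omega\}=\mu\big(\pa_\theta(t^2\omega\,\pa_v\psi)-\pa_v(\omega\,\pa_\theta\phi)\big).
\end{equation}
By Lemma \ref{prod}, $\|t\omega\pa_v\psi\|_0$ and $\|\omega\pa_\theta\phi\|_0$ are controlled. Dividing \eqref{divform} by $t$ and using \eqref{loss}, we control $\|tD\omega\|^{(1)}_{L^2L^2}$. By \eqref{comm} and \eqref{H1}, we then control $\Gamma\omega$ and $\Gamma\zeta$ in the same norm.

Next, $t^2\omega\pa_v\psi=\bo\pa_v\phi+t^2\zeta\pa_v\psi$ is controlled in $\|\cdot\|_{0;-1}$, by \eqref{stress}. So \eqref{divform} is controlled both in $\|\cdot\|_{0;-2}$ and in $\|\cdot\|^{(1)}_{L^2H^{-1}}$. Also,
\[
t^2D\zeta=\chi_0\Delta(t^2\pa_t\psi)+v\pa_\theta(\chi_0\Delta\phi)
\]
is controlled in $\|\cdot\|_{0;-2}$. By \eqref{zeta}, so is $t^2\{\bP,\bo\}$. Since $\{\bP,\bo\}$ is independent of time, $\pa_v$ acts on it as $-v^{-1}S$. Hence $t^2\{\bP,\bo\}$ is controlled in $\|\cdot\|^{(1)}_{L^2H^{-1}}$, and by \eqref{zeta} so is $t^2D\zeta$. Finally, $v\,t\Gamma\zeta=t^2D\zeta-tS\zeta$, and $\|t\zeta\|_{0;-1}$ is controlled by \eqref{interp}. We conclude that $\|t\Gamma\zeta\|^{(1)}_{L^2H^{-1}}$ is controlled.

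\vspace{1mm}\noindent\textbf{Step \# 2: The streamline average.} Let $z=P_0\zeta-Q_1$. By \eqref{pseudo}, $v\pa_vz=tQ_2-Sz$. Thus \eqref{Q} controls $\|t^2z\|^{(1)}_{L^2H^{-1}}$, and hence also $\|P_0w\|^{(1)}_{L^2H^{-1}}$.

\vspace{1mm}\noindent\textbf{Step \# 3: A parametrix.} Let $f=\pa_\theta^{-2}\zeta_{\neq}$ and $\phi^0=|\nabla v|^{-2}f$. The coefficient of $\pa_v^2$ in $\Delta$ is $|\nabla v|^2$. Hence $\Delta\phi^0-\pa_v^2f$ is a sum of derivatives of order at most one of $f$ and $\pa_\theta f$, with admissible coefficients. It is therefore controlled in $\|\cdot\|_{0;-1}$. Moreover,
\[
\pa_v^2f-w=(\pa_v-t\pa_\theta)\pa_\theta^{-2}\Gamma\zeta_{\neq}-P_0w .
\]
By the first two steps, $w-\Delta\phi^0$ is controlled in $\|\cdot\|^{(1)}_{L^2H^{-1}}$. Since $\phi^0$ is supported in $\T\times I_1$, we have $\phi-\phi^0=\cE(w-\Delta\phi^0)$. So $\|\phi-\phi^0\|^{(1)}_{L^2H^1}$ is controlled.

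\vspace{1mm}\noindent\textbf{Step \# 4: Embedding.} For any smooth $g$ with compact support in $v$, and for $V=\pa_v$ or $V=\Gamma$,
\[
\|g\|_{L^\infty}\lesssim\sum_{i,j\le1}\|\pa_\theta^iV^jg\|_{L^2},\qquad\|g\|_{L^\infty(J;L^2)}\lesssim\|g\|_{L^2(J;L^2)}+\|Sg\|_{L^2(J;L^2)} .
\]
The case $V=\Gamma$, also used in \cite{BHIW}, reduces to $V=\pa_v$ through $\theta\mapsto\theta-tv$. The second inequality follows from $t\pa_t\|g\|_{L^2}^2=2\langle Sg,g\rangle-\|g\|_{L^2}^2$ and the lower bound on the length of $J$.

Each inequality costs one $Z$-derivative. Taking $V=\Gamma$ for $\omega$, and $V=\pa_v$ for $\phi-\phi^0$, we control both in $\|\cdot\|^{(3)}_{L^\infty L^\infty}$. The bound on $\omega$ implies the same bound on $\phi^0$. Lastly, each component of $\Xi$ is a combination of $\phi$ and the $Z_i\phi$ with admissible coefficients, because
\[
t\pa_v\psi=\kappa^{-2}Z_2\phi,\qquad t^2\pa_t\psi=t^{-1}(S-2)\phi+\kappa^{-2}vZ_2\phi .
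\]
By \eqref{loss}, $Y_J$ is controlled.
\end{proof}

\section{Coordinate System Estimates}\label{sec:renew}

We now derive $\mathbf H(KT,C_*R)$ from \eqref{out}. Primes denote the objects associated with $KT$. Note that $\beta_{KT}-\beta_T\ge\frac12T^{-1/4}$ and $R^{40}\le T^{1/5}$.

\subsection{The first eight derivatives}

We have $\{\psi,\omega\}=\mu(\Gamma\psi\,\pa_\theta\omega-\pa_\theta\psi\,\Gamma\omega)$ and $v\,t\Gamma\psi=(tD-S)(t\psi)$. It follows that
\begin{equation}\label{nf}
tD\Big(\omega+\frac\mu v\,t\psi\,\pa_\theta\omega\Big)=\frac\mu v\,t\psi\,\pa_\theta(tD\omega)+\frac\mu vS(t\psi)\,\pa_\theta\omega+\mu\,t\pa_\theta\psi\,\Gamma\omega .
\end{equation}
By \eqref{main} and \eqref{comm}, $tD\omega$ and $\Gamma\omega$ are polynomials in $\Xi$ and $Z\omega$ with admissible coefficients. The correction on the left of \eqref{nf}, and each term on the right, contain the factor $t\psi=\phi/t$ or a $Z$-derivative of it. By \eqref{out}, these terms and their $Z$-derivatives of order at most eight are bounded by $C_KR^{40}\ve/T$. Since $Z_1$ and $S$ commute with $tD$, we get
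\begin{equation}\label{low}
\|Z^\al\omega(t)\|_{L^2}\le\beta_T\ve\,(n!)^p+\ve T^{-1/2},\qquad T\le t\le KT,\quad|\al|\le8,
\end{equation}
first for $\al_2=0$. Now $Z_2=-\kappa^2Z_1+\kappa^2t^{-1}\Gamma$. So $Z^\al\omega$ differs from $(-\kappa^2)^{\al_2}Z_1^{\al_1+\al_2}S^{\al_3}\omega$ by at most $C_KR^{40}\ve/T$, and \eqref{low} holds in general.

\subsection{The new background}

\begin{lemma}\label{avg}
Let $f$ be defined on $[T_1/2,T_1]\times\T\times I_3$. For $m\ge1$ and $R_1\ge1$,
\[
[\cA_{T_1}f]_{m,CR_1}\lesssim[f]_{m,R_1},\qquad[\cA_{T_1}f]_{m,CR_1;L^2}\lesssim[f]_{m,R_1;L^2L^2},
\]
with ordinary derivatives on the left and $Z$-derivatives on the right.
\end{lemma}
\begin{proof}
Write $v\pa_v=t\pa_t-S$ and integrate by parts in time:
\[
\pa_\theta^i(v\pa_v)^l\cA_{T_1}f=\sum_{j\le l}\binom lj\int\big((-\pa_rr)^j\vartheta\big)(r)\,\big(\pa_\theta^i(-S)^{l-j}f\big)(rT_1)\,dr .
\]
Since $\vartheta$ is Gevrey-$p$, this proves the claim in the variables $(\theta,\log v)$. Lemma \ref{calc} transfers it to $(\theta,v)$.
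\end{proof}

\begin{proof}[End of the proof of Proposition \ref{step}]
By the second part of Lemma \ref{ell}, the bounds \eqref{out} on $\Xi$ remain true on $\T\times I_3$ with $\Psi-\bP$ in place of $\psi$. By Lemma \ref{avg}, they also hold on $[KT/2,KT]$ with
\[
\Psi-\bP'=(\Psi-\bP)-\cA_{KT}(\Psi-\bP)
\]
in place of $\psi$. Here and below, the radius changes only by factors independent of $K$.

\vspace{1mm}\noindent\underline{Proof of \eqref{H1}.} We have $\bo'-\bo=\chi_0\Delta\cA_{KT}\psi$. By Lemmas \ref{avg} and \ref{calc}, in Cartesian coordinates,
\begin{equation}\label{incr}
[\bo'-\bo]_{30,CR}\le C_KR^{40}T^{-2}\ve\le\ve T^{-7/4}.
\end{equation}
This gives the first bound in \eqref{H1}. For the second, use the first identity in \eqref{defect} with $KT$ in place of $T$. It expresses $\{\bP',\bo'\}$ through second derivatives of the averages of $\pa_t\Psi$ and of $\nabla(\Psi-\bP')\otimes\nabla(\Psi-\bP')$. Both functions are bounded by $C_K\ve T^{-2}$ in $[\cdot]_{4,CR}$. Lemma \ref{avg} gives $[\{\bP',\bo'\}]_{20,CR}\le C_KR^{40}T^{-2}\ve\le\ve/(KT)$.

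\vspace{1mm}\noindent\underline{Change of chart.} By Lemma \ref{chart} and \eqref{incr}, $(\theta',v')-(\theta,v)$ is $O(T^{-7/4})$ in $[\cdot]_{28,CR}$. Hence the change of space-time coordinates
\[
(\theta,\ \kappa^{-2}tv,\ \log t)\mapsto(\theta',\ \kappa^{-2}tv',\ \log t)
\]
differs from the identity by at most $C_KT^{-3/4}\le T^{-1/2}$ in $[\cdot]_{28,CR}$. By Lemma \ref{calc}, the bounds above carry over to the new vector fields. The amplitude and the radius change by factors independent of $K$.

\vspace{1mm}\noindent\underline{Proof of \eqref{H3}.} The derivatives $\pa_{\theta'}$ and $\pa_{v'}$ differ from $\pa_\theta$ and $\pa_v$ by $O(T^{-7/4})\pa_\theta+O(T^{-7/4})\pa_v$. Thus the new left-hand side of \eqref{H3} is at most $C_K\ve$. This constant does not depend on $A$, and we take $A\ge C_K$.

\vspace{1mm}\noindent\underline{Proof of \eqref{H2}.} For $|\al|\le8$, the change of chart alters $\|Z^\al\omega\|_{L^2}$ by $O(\ve T^{-1/2})$. So \eqref{low} gives the required bound with $\beta_{KT}$. For $n=|\al|\ge9$, the first estimate in \eqref{out} gives
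\[
\|(Z')^\al\omega\|_{L^2}\le C\ve(CR)^{n-8}(n!)^p\le\ve(C_*R)^{n-8}(n!)^p
\]
for a large $C_*$ independent of $K$. Finally, the motion of the support and the change of chart alter $\operatorname{dist}(v,I_0)$ by $O(1/T)$, which is less than $(\beta_{KT}-\beta_T)d_0$.
\end{proof}

\section{Proof of Theorem \ref{thm}}\label{sec:end}

Fix $K$ so large that Proposition \ref{step} applies, $C_*\le K^{1/200}$ and $\kappa\le1/400$. Then fix $A$ and a large $T_0$.

\subsection{The initial interval}

We first bound the time derivatives at $t=1$. Let $N_j=(j!)^p/(1+j)^2$, so that $\sum_i\binom jiN_iN_{j-i}\lesssim N_j$. We claim that
\[
\|\pa_t^l\pa_x^\beta\omega(1)\|_{H^2(\Omega)}\le C\epsilon\Lambda_2^l\Lambda_1^{|\beta|}N_{l+|\beta|},
\]
where $\Lambda_1$ is large and $\Lambda_2=C\Lambda_1$. For $l=0$ this follows from \eqref{reg}. Suppose that it holds up to order $l$. As in Lemma \ref{chart}, the corresponding derivatives of $U$ obey the same bounds near $\cR$, with a constant in place of $C\epsilon$. The Leibniz rule applied to $\pa_t\omega=-\dv(U\omega)$ then gives the claim at order $l+1$. In the chart of $\Psi_*$, it follows that $\|Z^\al\omega(1)\|_{L^2}\le C^{n+1}\epsilon(n!)^p$.

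On $[1,T_0]$ we use this chart, with $\psi=\cE\omega$ and $a_n=\lambda^{(n-8)_+}(n!)^{-\sigma}t^{-\kappa(n+1)}$, where $\lambda$ is a small constant. Let $E=\sum E_\al$ be as in the proof of Proposition \ref{pvort}. Lemma \ref{ell} and the ordinary Sobolev inequality give
\[
\|b_l\|_0+\|b_l\|_\flat+\|\omega\|_\flat\le C_{T_0}E .
\]
That proof therefore yields $E\le C\epsilon+C_{T_0}E^2$. By continuity, $E\le2C\epsilon$ for small $\epsilon$, uniformly in $N$, and the support moves by $O(C_{T_0}\epsilon)$.

Consequently $\omega$ and $\Xi$ obey all the bounds in \eqref{out} on $[1,T_0]$, with amplitude $C_{T_0}\epsilon$ and with $R=CT_0^\kappa$. By Lemmas \ref{avg} and \ref{chart}, $[\cA_{T_0}\omega]_{30,CR}\le C_{T_0}\epsilon$, and the corresponding change of space-time coordinates is $O(C_{T_0}\epsilon)$-close to the identity. Lemma \ref{calc} now gives $\mathbf H(T_0,R_0)$, with $R_0=CT_0^\kappa\le T_0^{1/200}$ and $\ve=C_{T_0}\epsilon$.

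\subsection{Convergence}

By Proposition \ref{step}, $\mathbf H(T_j,C_*^jR_0)$ holds for every $T_j=K^jT_0$. From now on constants may depend on $K$ and $T_0$. Let $\bo_j$, $\bP_j$ and $(\theta_j,v_j)$ be the objects associated with $T_j$.

By \eqref{incr}, $\bo_j$ converges in $C^{30}$ to some $\omega_\infty$ of size $O(\epsilon)$. Set $\Psi_\infty=\Psi_*+\cG\omega_\infty$. By \eqref{H1}, $\{\Psi_\infty,\omega_\infty\}=0$, so $U_\infty$ is steady. By Lemma \ref{chart}, the charts converge in $C^{28}$, at the rate $T_j^{-7/4}$, to a chart $(\theta_\infty,v_\infty)$ with $U_\infty\cdot\nabla=v_\infty\pa_{\theta_\infty}$. It suffices to prove (i) and (ii) for $T_j\le t\le T_{j+1}$, since they are trivial for $t\le T_0$.

\vspace{1mm}\noindent\underline{Proof of (i).} Where $\chi(v_j)=1$, \eqref{out} gives
\[
t^2|\Psi-\bP_j|+t|\nabla(\Psi-\bP_j)|+t^2|\{\Psi,\bP_j\}|\lesssim\epsilon,
\]
because $\{\Psi,\bP_j\}=-v\pa_\theta\psi$ there. On the rest of $\Omega$ the Green function acts as a smooth kernel, so $\Psi-\bP_j$ is bounded in $C^1$ by $C\|\zeta\|_{H^{-2}}\lesssim\epsilon t^{-2}$. Thus the displayed bound holds throughout $\Omega$. By Lemma \ref{avg}, $\bP_{j+1}-\bP_j=\cA_{T_{j+1}}(\Psi-\bP_j)$ is $O(\epsilon T_j^{-2})$ in $C^1(\overline\Omega)$. Summing over $j$, the same is true of $\Psi_\infty-\bP_j$. This proves (i).

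\vspace{1mm}\noindent\underline{Proof of (ii).} In the $j$th chart let $f_j(z,v)=\omega(T_j,z+T_jv,v)$. Its derivatives are $\pa_\theta\omega$ and $\Gamma\omega$, so $f_j$ is Lipschitz with constant $C\epsilon$. The identity \eqref{nf} involves at most two $Z$-derivatives of $\omega$ and $\Xi$, and these are bounded in \eqref{out} without any power of $R$. Integrating it along the flow of $D$ gives
\[
|\omega(t)-f_j(\theta_j-tv_j,v_j)|\lesssim\epsilon/T_j .
\]
Replacing the chart by its limit, we obtain
\[
|\omega(t)-f_j(\theta_\infty-tv_\infty,v_\infty)|\lesssim\epsilon T_j^{-3/4},\qquad T_j\le t\le T_{j+1}.
\]
At $t=T_{j+1}$ this shows that $\|f_{j+1}-f_j\|_{L^\infty}\lesssim\epsilon T_j^{-3/4}$. Hence $f_j$ converges at this rate to a Lipschitz function $f_\infty$, and (ii) follows. \qed

\begin{thebibliography}{99}\small
\bibitem{AM} D. G. Andrews and M. E. McIntyre. On wave-action and its relatives. \emph{J. Fluid Mech.} 89 (1978).
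\bibitem{BHIW} J. Bedrossian, S. He, S. Iyer and F. Wang. Uniform inviscid damping and inviscid limit of the 2D Navier--Stokes equation with Navier boundary conditions. arXiv:2405.19249.
\bibitem{BM} J. Bedrossian and N. Masmoudi. Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations. \emph{Publ. Math. IH\'ES} 122 (2015).
\bibitem{BCM} E. Bru\`e, M. Coti Zelati and E. Marconi. Enhanced dissipation for two-dimensional Hamiltonian flows. \emph{Arch. Ration. Mech. Anal.} 248 (2024).
\bibitem{CS} A. Choffrut and V. \v{S}ver\'ak. Local structure of the set of steady-state solutions to the 2D incompressible Euler equations. \emph{Geom. Funct. Anal.} 22 (2012).
\bibitem{CDG} P. Constantin, T. D. Drivas and D. Ginsberg. Flexibility and rigidity in steady fluid motion. \emph{Comm. Math. Phys.} 385 (2021).
\bibitem{CZ} M. Coti Zelati. Stable mixing estimates in the infinite P\'eclet number limit. \emph{J. Funct. Anal.} 279 (2020).
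\bibitem{DM} Y. Deng and N. Masmoudi. Long-time instability of the Couette flow in low Gevrey spaces. \emph{Comm. Pure Appl. Math.} 76 (2023).
\bibitem{DE} T. D. Drivas and T. M. Elgindi. Singularity formation in the incompressible Euler equation in finite and infinite time. \emph{EMS Surv. Math. Sci.} 10 (2023).
\bibitem{FHR} E. Faou, R. Horsin and F. Rousset. On linear damping around inhomogeneous stationary states of the Vlasov-HMF model. \emph{J. Dynam. Differential Equations} 33 (2021).
\bibitem{HIZ} S. He, S. Iyer and W. Zhao. Nonlinear inviscid damping of Couette flow with vorticity perturbations supported up to the boundary. arXiv:2610.29975.
\bibitem{IJ1} A. D. Ionescu and H. Jia. Inviscid damping near the Couette flow in a channel. \emph{Comm. Math. Phys.} 374 (2020).
\bibitem{IJ3} A. D. Ionescu and H. Jia. Axi-symmetrization near point vortex solutions for the 2D Euler equation. \emph{Comm. Pure Appl. Math.} 75 (2022).
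\bibitem{IJ2} A. D. Ionescu and H. Jia. Non-linear inviscid damping near monotonic shear flows. \emph{Acta Math.} 230 (2023).
\bibitem{Kato} T. Kato. On classical solutions of the two-dimensional non-stationary Euler equation. \emph{Arch. Ration. Mech. Anal.} 25 (1967).
\bibitem{Kl} S. Klainerman. Uniform decay estimates and the Lorentz invariance of the classical wave equation. \emph{Comm. Pure Appl. Math.} 38 (1985).
\bibitem{LZ} Z. Lin and C. Zeng. Inviscid dynamical structures near Couette flow. \emph{Arch. Ration. Mech. Anal.} 200 (2011).
\bibitem{MZ} N. Masmoudi and W. Zhao. Nonlinear inviscid damping for a class of monotone shear flows in a finite channel. \emph{Ann. of Math.} 199 (2024).
\bibitem{Sh} J. Shatah. Normal forms and quadratic nonlinear Klein--Gordon equations. \emph{Comm. Pure Appl. Math.} 38 (1985).
\bibitem{WZZ} D. Wei, Z. Zhang and H. Zhu. Linear inviscid damping for the $\beta$-plane equation. \emph{Comm. Math. Phys.} 375 (2020).
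\bibitem{Ya} T. Yamanaka. A new higher order chain rule and Gevrey class. \emph{Ann. Global Anal. Geom.} 7 (1989).
\bibitem{Zi} C. Zillinger. Linear inviscid damping for monotone shear flows. \emph{Trans. Amer. Math. Soc.} 369 (2017).
\end{thebibliography}

\end{document}
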